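\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
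\newcommand{\tU}{\widetilde{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}

\title[The MMP for foliations of rank one]{A direct proof of the MMP for generalized foliated quadruples of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a direct proof of Li's theorem on the minimal model program (MMP) for log canonical generalized foliated quadruples of rank one on $\Q$-factorial klt projective threefolds. The proof uses no earlier foliated MMP and no reduction of foliation singularities, and it works in every dimension. The main point is that Wronskians along the leaves turn each step of the foliated MMP into a step of the MMP for an ordinary klt pair.
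\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The minimal model program for a foliation $\cF$ on a projective variety $X$ seeks a birational model on which $K_\cF$ is either nef or negative on the fibers of a fibration. For surfaces it goes back to McQuillan and Brunella \cite{McQ08,Bru15}. McQuillan treated foliations of rank one on varieties with quotient singularities \cite{McQ04}, and Cascini and Spicer treated log canonical foliated pairs of rank one on $\Q$-factorial klt threefolds \cite{CS20}. See \cite{CS26} for a survey.

Li \cite[Theorem 1.1]{Li25} extended the last result to the generalized foliated quadruples $(X,\cF,B,\bM)$ of \cite{LLM23}. The proof first establishes a cone theorem, by adjunction to surfaces and a cone theorem for numerical quadruples on surfaces. In the pseudo-effective case it then takes contractions, flips and termination from \cite{CS20}. These rest on the reduction of singularities of McQuillan and Panazzolo \cite{MP13} and on the construction of formal invariant surfaces around flipping curves. In the remaining case it uses the algebraicity criterion of \cite{CP19} and the MMP for algebraically integrable foliations \cite{LMX24}. Li has since proved the cone theorem in all dimensions \cite{Li26}, and outputs of the MMP are known to be unique in the pseudo-effective case \cite{CMS26,Li26}.

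\subsection{Main results}
We prove the following theorem without any of these inputs. For $\dim X=3$ it contains \cite[Theorem 1.1]{Li25}. We know of no earlier proof in this generality for $\dim X\geq4$.

\begin{theorem}\label{thm:main}
Let $(X,\cF,B,\bM)$ be an lc generalized foliated quadruple of rank one, where $X$ is a $\Q$-factorial klt projective variety, and put $K=K_\cF+B+\bM_X$. Then a $K$-MMP can be run, and every $K$-MMP terminates. It ends
\begin{enumerate}
\item with a minimal model of $(X,\cF,B,\bM)$ if $K$ is pseudo-effective, and
\item with a Mori fiber space otherwise.
\end{enumerate}
\end{theorem}

Divisorial contractions, flips and Mori fiber spaces all come from one statement.

\begin{theorem}\label{thm:boundary}
In the setting of Theorem~\ref{thm:main}, let $R$ be a $K$-negative extremal ray of the form $H^\perp\cap\NE(X)$, with $H$ a nef Cartier divisor. Then there is a $\Q$-divisor $\Delta\geq0$ such that $(X,\Delta)$ is klt and $(K_X+\Delta)\cdot R<0$.
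\end{theorem}

The one theorem that we quote from the birational geometry of foliations is Miyaoka's bend and break, which \cite{Li25} also uses. The other substantial inputs are the existence of klt contractions and flips, and Nakamaye's theorem. All three are stated in \S\ref{ss:quoted}.

\subsection{Idea of the proof}
The basic operation is to differentiate a section $s$ of a line bundle $L$ along a local generator $\partial$ of $\cF$. If $\partial^ks$ is the first derivative which does not vanish on a subvariety $W$, then it is a section of $(L+kK_\cF)|_W$. In Section~\ref{sec:cone} we deduce that the null locus of a supporting divisor is covered by invariant curves. This gives the part of the cone theorem that we need. The statement is known \cite{Li26}, and the strategy is that of \cite{BM16,CS24}. Differentiation replaces the invariant surfaces and the adjunction to them.

Section~\ref{sec:boundary} proves Theorem~\ref{thm:boundary}. We may assume that $(K_X+cK_\cF)\cdot R=0$ for some $c\geq0$. We look for $\Delta\sim_\Q\lambda(K_\cF+tH)$ with $\lambda>c$. By a residue formula of Camacho--Sad type, each invariant curve in $R$ passes through a singular point $P$ of $\cF$, where a natural generator has divergence $-(c+1)$. Let $v$ be a divisorial valuation centered at $P$, and let $\rho$ be the time needed for the flow to carry $v$ away from $P$. During this time the log discrepancy falls at the rate $c+1$, so $A_X(v)\geq(c+1)\rho$. On the other hand, Wronskians give divisors in $|K_\cF+tH|_\Q$ whose order along $v$, once we are allowed to differentiate, is asymptotically at most $\rho$. This leaves room for $\lambda=c+\frac12$. Termination is then short: each flip removes a connected component of the singular locus of $\cF$.

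Several ingredients have precedents. Realizing a foliated flip as a log flip is the strategy of \cite{CS20}, where the boundary is formal and invariant. The study of conormal bundles and eigenvalues along a negative curve follows McQuillan \cite{McQ04}, and termination by loss of singularities is in the spirit of \cite{McQ04,CS20}. Wronskians along a foliation are Pereira's extactic divisors \cite{Per01}. Etesse \cite{Ete21} used them to prove pseudo-effectivity of $K_\cF$, and foliated jets appear in \cite{CMS26}. Twisting a valuation by a one-parameter group is borrowed from K-stability; see \cite{CLi22}. What we add is the use of these tools to construct a global klt boundary.

\section{Preliminaries}

We work over $\CC$ and use the terminology of \cite{KM98}. Throughout, $X$ is a normal projective $\Q$-factorial variety of dimension $n$, and $\cF\cong\cO_X(-K_\cF)$ is a saturated subsheaf of rank one of $T_X$. We fix $r>0$ such that $rK_\cF$ and $rK_X$ are Cartier. A divisor is \emph{pseudo-effective on} a subvariety $W$ if its pullback to the normalization $W^\nu$ is pseudo-effective. This can be checked after pulling back by a surjective morphism of projective varieties.

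\subsection{Basic definitions}

\begin{definition}[Charts]
A \emph{chart} is an index one cover $\tU\to U$ of $K_\cF$ over an affine open set, together with a vector field $\partial$ which generates the induced foliation and is an eigenvector of the Galois group. The cover is \'etale in codimension one, and $(\partial^kg)^r\in\cO(U)$ for all $g\in\cO(U)$. When working at a point of $X$, we use a chart with a single point above it.
\end{definition}

Over their overlap, two charts have a common finite \'etale cover, on which $\partial'=u\partial$ for a unit $u$. If a section of a line bundle is given by $s$ and $s'=hs$ in two trivializations, then
\begin{equation}\label{eq:change}
\partial'^ks'=hu^k\,\partial^ks+\sum_{i<k}c_i\,\partial^is,\qquad c_i\text{ regular}.
\end{equation}
For a local generator $\omega$ of $\cO_X(rK_X)$, the \emph{divergence} of $\partial$ is defined by the Lie derivative: $L_\partial\omega=r(\dv\partial)\omega$. It is regular because $\tU$ is normal. At a zero of $\partial$, its value does not depend on $\omega$.

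\begin{definition}[Invariance]
A closed subset of $X$ is \emph{invariant} if in every chart the ideal of its reduced preimage is $\partial$-stable, or equivalently if this preimage is preserved by the local flow of $\partial$. The invariant closed points form a closed set $\Sing^+\cF$.
\end{definition}

We freely use two facts due to Seidenberg \cite{Sei66,Sei67}. A derivation of a Noetherian domain over $\CC$ extends to the normalization, and the minimal primes of a stable ideal are stable.

Valuations are real and trivial on $\CC$, and are extended to charts when necessary. The value of a valuation on an $\R$-Cartier divisor of a birational model is computed with local equations at its center. For $v=\ord_E$, let $A_X(v)$ be the usual log discrepancy, and put $A_\cF(v)=a(E,\cF)+\epsilon(E)$. Here $\epsilon(E)$ is $0$ if $E$ is invariant for the induced foliation and $1$ otherwise. We extend both functions homogeneously to multiples of $\ord_E$. In a chart containing the center of $v$,
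\begin{equation}\label{eq:AF}
A_\cF(v)=\max_{g\in\CC(X)^*}\bigl(v(g)-v(\partial g)\bigr).
\end{equation}
Indeed, if $\partial_E$ generates the foliation at the generic point of $E$, then $\partial=h\partial_E$ with $\ord_Eh=-a(E,\cF)$, and the maximum of $\ord_E(g/\partial_Eg)$ is $\epsilon(E)$.

\begin{definition}[Generalized foliated quadruples]
A \emph{generalized foliated quadruple} (\emph{gfq}) $(X,\cF,B,\bM)$ is given by an $\R$-divisor $B\geq0$ and a b-divisor $\bM$ which descends to a nef $\R$-divisor $\bM_Y$ on some projective resolution $\mu\colon Y\to X$. We write
\[
\Gamma=B+\bM_X,\qquad K=K_\cF+\Gamma,\qquad \mu^*\Gamma=\bM_Y+G.
\]
The negativity lemma gives $G\geq0$. The gfq is \emph{lc} if $a(E,\cF,B,\bM)\geq-\epsilon(E)$ for all $E$, that is, if
\begin{equation}\label{eq:lc}
v(G)\leq A_\cF(v)\quad\text{for every divisorial valuation }v.
\end{equation}
In that case $A_\cF\geq0$.
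\end{definition}

\subsection{Derivatives along the foliation}

\begin{lemma}\label{lem:leading}
Let $s$ be a section of a line bundle $L$ on $X$. Let $\mu\colon Y\to X$ be a normal projective birational model, $F$ a $\Q$-Cartier $\Q$-divisor on $Y$, and $Z\subset Y$ a subvariety. Over a chart, write the divisor of $\mu^*(\partial^is)^r$ as $r(F+D_i)$. Suppose that over every chart meeting $\mu(Z)$ the divisors $D_0,\dots,D_k$ are effective, and that $Z\subset\Supp D_i$ for $i<k$ but not for $i=k$. Then $\mu^*(L+kK_\cF)-F$ is pseudo-effective on $Z$.
\end{lemma}

\begin{proof}
On a finite cover, divide \eqref{eq:change} by a local equation of $F$ and restrict to the preimage of $Z$. The terms with $i<k$ vanish. Hence suitable powers of the remaining terms glue to a nonzero section of a multiple of $\mu^*(L+kK_\cF)-F$ on $Z^\nu$.
\end{proof}

By \eqref{eq:change}, once the $D_i$ are effective it suffices to check the condition on $Z$ in one chart.

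For a divisorial valuation $v$ centered in a chart and for $\tau\geq0$, put
\[
v_\tau(g)=\min_{k\geq0}\bigl(v(\partial^kg)+k\tau\bigr),\qquad g\in\cO(\tU).
\]
This is the Gauss valuation of the series $e^{T\partial}g=\sum\partial^kg\,T^k/k!$, with $T$ of value $\tau$. Since $e^{T\partial}$ is a ring homomorphism, $v_\tau$ is a valuation. It satisfies $v_\tau(\partial g)\geq v_\tau(g)-\tau$ for all regular, hence all rational, functions $g$. By \eqref{eq:change}, the restriction of $v_0$ to $\CC(X)$ is independent of the chart. If the center of $v$ is invariant, then $v_0$ has the same center.

The next lemma lets us apply \eqref{eq:lc} to $v_\tau$ without knowing that it is divisorial.

\begin{lemma}\label{lem:val}
Let $G\geq0$ be any $\R$-divisor on a projective resolution $Y$ of $X$ which satisfies \eqref{eq:lc}. Let $w$ be a valuation centered in a chart $\tU$, and let $0\neq x\in\cO(\tU)$ satisfy $w(x\partial g)\geq w(g)$ for all $g$. Then $w(G)\leq w(x)$. In particular, $v_0(G)=0$ for every divisorial $v$.
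\end{lemma}

\begin{proof}
Put $\theta=x\partial$. Let $V\subset Y$ be an affine open set meeting the center of $w$, on which the components of $G$ have equations $g_i$. The functions $\theta g_i/g_i$, and a finite set of generators of $\cO(V)$, lie in the valuation ring $\cO_w$. Write them with a common denominator $b\in\cO(\tU)$. The ideal $\fa=\{g\in\cO(\tU)\mid w(g)\geq w(b)\}$ is $\theta$-stable. Hence so are $\cO(\tU)[\fa/b]$ and its normalization $\cA\subset\cO_w$. By construction $\cO(V)\subset\cA$ and $\theta g_i\in g_i\cA$.

Thus every component $E$ of the pullback of $G$ to $\Spec\cA$ is $\theta$-stable, so $\ord_E(\theta g)\geq\ord_Eg$ for all $g$. Now \eqref{eq:AF} and \eqref{eq:lc} give $\ord_EG\leq\ord_Ex$. So on $\Spec\cA$ the divisor of $x$ is at least $G$. Since $w$ has a center there, $w(G)\leq w(x)$.
\end{proof}

\subsection{Quoted theorems}\label{ss:quoted}

\begin{theorem}[Bend and break; {\cite{Miy87}, \cite[Corollary 2.28]{Spi20}}]\label{thm:bb}
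Let $\mathcal G$ be a foliation on a normal projective variety $W$ of dimension $d$, and let $\Theta\geq0$ be such that $K_{\mathcal G}+\Theta$ is $\Q$-Cartier. Let $D_1,\dots,D_d$ be nef $\R$-divisors with $D_1\cdots D_d=0$ and $(K_{\mathcal G}+\Theta)\cdot D_2\cdots D_d<0$. Then a general point of $W$ lies on a rational curve $C$ tangent to $\mathcal G$ with $D_1\cdot C=0$.
\end{theorem}

\begin{theorem}[Nakamaye's theorem; {\cite[Theorem 1.4]{Bir17}}]\label{thm:null}
Let $H$ be a nef $\R$-Cartier divisor on a projective variety. The union $\Null H$ of the positive-dimensional subvarieties on which $H$ is not big equals the augmented base locus $\mathbf B_+(H)$.
\end{theorem}

Recall that $\mathbf B_+(H)$ is the intersection of the supports of the effective $\Q$-divisors $D$ with $H-D$ ample. So $\Null H$ is closed, and it is empty only if $H$ is ample. Applying the theorem on an irreducible component of $\Null H$ shows that $H$ is not big on that component.

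\begin{theorem}[{\cite[\S\S3.1--3.7]{KM98}, \cite[Corollary 1.4.1]{BCHM10}}]\label{thm:classical}
Let $(X,\Delta)$ be a $\Q$-factorial projective klt pair and $R$ a $(K_X+\Delta)$-negative extremal ray. Then $R$ has a contraction $f\colon X\to Z$ to a projective variety, and Cartier divisors trivial on $R$ descend to $Z$ up to linear equivalence. If $f$ is small, its flip exists. The output of a divisorial contraction or a flip is $\Q$-factorial and klt.
\end{theorem}

\subsection{Graded sequences of ideals}

The following consequence of subadditivity is well known; cf.\ \cite{JM12}.

\begin{lemma}\label{lem:uniform}
Let $X$ be klt, let $\fa_\bullet$ be a graded sequence of nonzero ideal sheaves, and let $\eta>0$. There is an $m$ such that every divisorial valuation $v$ satisfies
\[
\frac{v(\fa_m)}m\leq\inf_j\frac{v(\fa_j)}j+\eta A_X(v).
\]
\end{lemma}

\begin{proof}
Let $Y$ be a log resolution of $X$. Since $X$ is klt, $A_Y\leq bA_X$ for a constant $b$. Fix an integer $p\geq b/\eta$. The asymptotic multiplier ideal $\mathcal J=\mathcal J(Y,\fa_\bullet^p)$ equals $\mathcal J(Y,\fa_m^{p/m})$ for some $m$. Hence $v(\mathcal J)\geq\frac pmv(\fa_m)-A_Y(v)$. Subadditivity \cite[Theorem 11.2.3]{Laz04} gives $\fa_j^p\cO_Y\subset\mathcal J(Y,\fa_\bullet^{jp})\subset\mathcal J^j$, so $v(\mathcal J)\leq\frac pjv(\fa_j)$ for all $j$. Combine the two inequalities.
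\end{proof}

\section{Cone theorem}\label{sec:cone}

In this section $(X,\cF,B,\bM)$ is an lc gfq.

\subsection{Restriction to subvarieties}

\begin{lemma}\label{lem:gamma}
For every subvariety $W\subset X$ there is $\sigma\in[0,1]$ such that $\Gamma+\sigma K_\cF$ is pseudo-effective on $W$. If $W$ is invariant, we may take $\sigma=0$.
\end{lemma}

\begin{proof}
We may assume that $W\neq X$ and that $Y$ contains a prime divisor $E$ with image $W$. Put $v=\ord_E$. If $W$ is invariant, the center of $v_0$ on $Y$ maps onto $W$. By Lemma~\ref{lem:val} it is not contained in $\Supp G$, so $\mu^*\Gamma=\bM_Y+G$ is pseudo-effective on it.

If $W$ is not invariant, some chart has a regular function $x$ with $v(x)>0=v(\partial x)$. For $0<\tau<v(x)$ we have $v_\tau(x)=\tau$, so Lemma~\ref{lem:val} gives $v_\tau(G)\leq\tau$. Take a $\Q$-divisor $0\leq G'\leq G$ close to $G$, and an effective ample $\Q$-divisor $M'$, numerically close to $\bM_Y$, with $v_\tau(M')=0$. Put $D=\mu_*(G'+M')$. The exceptional divisor $\mu^*D-G'-M'$ depends linearly on the numerical class of $G'+M'$, and it is zero for the class $\mu^*\Gamma$. So we can arrange that $v_\tau(D)\leq\tau+\tau^2$, and that the class of $D$ tends to that of $\Gamma$ as $\tau\to0$.

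Let $s$ be the section defining a Cartier multiple $mD$. Let $k$ attain the minimum in the definition of $v_\tau(s)$, and put $b=v(\partial^ks)\geq0$. Then $v(\partial^is)>b$ for $i<k$. By Lemma~\ref{lem:leading} with $F=bE$, the divisor
\[
\mu^*\Bigl(D+\frac kmK_\cF\Bigr)-\frac bmE,\qquad\text{where}\quad\frac bm+\frac km\tau\leq\tau+\tau^2,
\]
is pseudo-effective on $E$. As $\tau\to0$ we have $b/m\to0$, and along a subsequence $k/m$ tends to some $\sigma\in[0,1]$.
\end{proof}

The first half of the next lemma is \cite[Fact I.ii.4]{MP13}. We include the usual argument by weights; cf.\ \cite{CS26}.

\begin{lemma}\label{lem:sing}
Let $W\subset\Sing^+\cF$ be a subvariety, and let $(\cO,\fm)$ be the local ring of a chart at a point over the generic point of $W$. Then the endomorphism $\partial$ of $\fm/\fm^2$ is not nilpotent. Moreover, $K_\cF$ is pseudo-effective on $W$.
\end{lemma}

\begin{proof}
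We have $\partial\cO\subset\fm$, so $\partial$ is linear on $\fm/\fm^2$ over the residue field. If it is nilpotent, then $\fm$ has generators $x_1,\dots,x_d$ with $\partial x_i\in(x_{i+1},\dots,x_d)+\fm^2$. Let $t$ be a variable with $\partial t=0$. The derivation $t^{-1}\partial$ preserves the ring $\cO[t,x_1/t^{d+1},\dots,x_d/t^{2d}]$, in which $t$ is not a unit. So it preserves the normalization, and every prime divisor of the normalization over $t=0$. The valuation $v$ of such a divisor satisfies $v(\partial g)\geq v(g)+v(t)$ for all $g$. Its restriction to $\CC(X)$ is nontrivial, hence divisorial by Abhyankar's inequality. Then \eqref{eq:AF} gives $A_\cF(v)<0$, a contradiction.

Thus $\partial^i$ has nonzero trace on $\fm/\fm^2$ for some $i>0$. If $I$ is the ideal of the reduced preimage of $W$, then $\partial$ is an endomorphism of the coherent sheaf $I/I^2$, so this trace is integral over $\cO_W$. It is multiplied by $u^i$ when $\partial$ is replaced by $u\partial$. Its $r$-th power is therefore a nonzero section of $irK_\cF$ on $W^\nu$.
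\end{proof}

If $W$ is invariant and not contained in $\Sing^+\cF$, then $\cF$ induces a foliation $\cF_W$ of rank one on $W^\nu$. The vector field $\partial$ is regular on the normalized preimage of $W$. So at each codimension one point of $W^\nu$ it is a regular multiple of a generator of $\cF_W$, and
\begin{equation}\label{eq:adj}
K_\cF|_{W^\nu}\sim_\Q K_{\cF_W}+\Theta,\qquad\Theta\geq0.
\end{equation}

\subsection{Invariant curves}

\begin{proposition}\label{prop:curve}
Let $C$ be an invariant irreducible curve with $K_\cF\cdot C<0$.
\begin{enumerate}
\item $C$ is rational and $K_\cF\cdot C\geq-2$.
\item If $C\cap\Sing^+\cF=\emptyset$, then $D\cdot C\geq0$ for every effective divisor $D$.
\item Suppose that $(K_X+cK_\cF)\cdot C=0$ with $c\geq0$. Then exactly one point $p\in C^\nu$ maps to $\Sing^+\cF$. At its image $P$ the divisor $K_\cF$ is Cartier, and $\cF$ has a generator $\partial$ with $(\dv\partial)(P)=-(c+1)$. For any such generator, the eigenvalue of $\partial$ on $T_p^*C^\nu$ is a positive integer, and $1$ lies in the group $\Lambda$ generated by the eigenvalues of $\partial$ on $\fm_P/\fm_P^2$.
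\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1.} We prove (1) and set up a residue formula. By Lemma~\ref{lem:sing}, $C\not\subset\Sing^+\cF$. The normalized branches of the preimages of $C$ in the charts make $C^\nu$ into an orbifold curve $\cC$. For $q\in C^\nu$, let $e_q$ be the order of the stabilizer and $n_q$ the vanishing order of $\partial$ on the branch. Then $n_q>0$ exactly when $q$ maps to $\Sing^+\cF$, and \eqref{eq:adj} reads
\[
0>K_\cF\cdot C=\deg K_{C^\nu}+\sum_q\theta_q,\qquad\theta_q=1+\frac{n_q-1}{e_q}\geq0.
\]
This proves (1). It also shows that at most one point $p$ has $n_p>0$. If $p$ exists, then $\theta_p<2$ and there is at most one orbifold point other than $p$.

By a \emph{connection} on a vector bundle $\cE$ on $\cC$ we mean a map $\cE\to\cE\otimes K_\cF$ satisfying the Leibniz rule along $\cF$. In a chart, this is an action of $\partial$. Let $L$ be a line bundle with a connection. Near $q$, take a generator $s$ which is an eigenvector of the stabilizer, write $\partial s=\kappa s$, and let $dT$ be the meromorphic form dual to $\partial$. The form $\kappa\,dT$ descends to $C^\nu$. There it has a pole of order at most $\theta_q$, with equality exactly when $\kappa(q)\neq0$. So it is holomorphic unless $q=p$, and the residue theorem gives
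\begin{equation}\label{eq:res}
\deg L=-\Res_p(\kappa\,dT),
\end{equation}
where the right side is zero if $p$ does not exist.

We use two kinds of connections. First, $r(K_X-K_\cF)$ has one with $\kappa=r\dv\partial$ for the generator $\omega\otimes\partial^r$, because $\dv(u\partial)=u\dv\partial+\partial u$. Second, let $I$ be the ideal of the reduced preimage of $C$ in the charts. Since $I$ is $\partial$-stable, the pullback of $I^k$ to $\cC$ modulo torsion is a vector bundle $\cE_k$ with a connection.

\medskip
\emph{Step 2.} We prove (2). Let $\cE'\subset\cE_k$ be the maximal destabilizing subbundle. The linear map $\cE'\to(\cE_k/\cE')\otimes K_\cF$ induced by the connection vanishes, since $K_\cF\cdot C<0$. So $\det\cE'$ has a connection, and $\deg\cE'=0$ by \eqref{eq:res}. Hence every subsheaf of $\cE_k$ has degree at most $0$.

We may assume that $D$ is Cartier. Along $C$ each chart is locally the product of a leaf and a transversal, so $I^k/I^{k+1}=\cE_k$ is locally free. The largest $k$ with $\cO(-D)\subset I^k$ gives a nonzero map $\cO(-D)|_{\cC}\to\cE_k$. Thus $D\cdot C\geq0$.

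\medskip
\emph{Step 3.} From now on we are in the setting of (3). Since $(K_X-K_\cF)\cdot C>0$, the point $p$ exists by \eqref{eq:res}. We show that $n_p=1$.

A vector bundle on a projective line with at most two orbifold points is a sum of line bundles \cite{MT16}. Write $\cE_k=\bigoplus L_i$ with non-increasing degrees. For $j>i$ the component $L_i\to L_j\otimes K_\cF$ of the connection is linear, hence zero. So the connection is triangular, and its diagonal entries are connections on the $L_i$. The eigenvalues of $\partial$ on the fiber of $\cE_k$ at $p$ are the corresponding numbers $\kappa_i(p)$.

Suppose that $n_p\geq2$. Then $\theta_p\in(1,2)$ is not the order of a pole, so all $\kappa_i(p)$ vanish, for every $k$. The eigenvalue of $\partial$ on the branch is also zero. Let $\hO$ be the completed local ring of the chart over $P$, let $\fq$ be the prime of the branch, and let $\partial_s$ be the semisimple part of $\partial$ on $\hO$. Then $\partial_s$ kills the completion of each $\cE_k$ at $p$, and hence its generic fiber $\fq^k\hO_\fq/\fq^{k+1}\hO_\fq$. By Krull's intersection theorem, every nonzero eigenvector of $\partial_s$ has a nonzero class in one of these quotients. Thus $\partial_s=0$, contradicting Lemma~\ref{lem:sing}.

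\medskip
\emph{Step 4.} Choose $q\neq p$ so that there is no orbifold point outside $\{p,q\}$, and put $e=e_q$. By Step 3, $K_\cF\cdot C=-1/e$, so $(K_X-K_\cF)\cdot C=(c+1)/e$. As $\theta_p=1$, formula \eqref{eq:res} shows that $\dv\partial$ does not vanish over $P$. Then $\partial/\dv\partial$ is a Galois-invariant generator, so $K_\cF$ is Cartier at $P$ and $e_p=1$. Scale a generator so that $(\dv\partial)(P)=-(c+1)$, and let $\alpha$ be its eigenvalue on $T_p^*C^\nu$. Now \eqref{eq:res} reads $\deg L=-\kappa(p)/\alpha$. Taking $L=r(K_X-K_\cF)$ gives $\alpha=e$.

The group $\Lambda$ contains all eigenvalues of $\partial$ on the rings $\cO_{X,P}/\fm_P^j$. Functions on $C$ attain all large vanishing orders at $p$, so $e\in\Lambda$. For the summands $L_i$ of $\cE_1$, the integers $e\deg L_i=-\kappa_i(p)$ also lie in $\Lambda$. Modulo $e$ and up to sign, they are the characters of the stabilizer on the fiber of $\cE_1$ at $q$. This fiber is the cotangent space of a transversal hypersurface, which we may take stable under the stabilizer. No nontrivial element fixes the hypersurface pointwise, because the chart is \'etale in codimension one. So the action on the fiber is faithful, the characters generate $\Z/e$, and $1\in\Lambda$.
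\end{proof}

\subsection{Cone theorem}

\begin{proposition}\label{prop:cover}
Let $A$ be an ample $\R$-divisor such that $H=K+A$ is nef. Then every point of $\Null H$ lies on an invariant curve $C$ with
\[
H\cdot C=0\qquad\text{and}\qquad 0<-K\cdot C\leq-K_\cF\cdot C\leq2.
\]
\end{proposition}

\begin{proof}
Let $W$ be an irreducible component of $\Null H$, of dimension $d$. Suppose that $W$ is not invariant. Then the local leaf through a general point of $W$ contains a point outside $\Null H$. By Theorem~\ref{thm:null}, there is a $\Q$-divisor $D\geq0$ avoiding that point with $H-D$ ample. The equation of a Cartier multiple of $D$ vanishes on $W$, but one of its derivatives does not. By Lemma~\ref{lem:leading}, $D+tK_\cF$ is pseudo-effective on $W$ for some $t>0$. With $\sigma$ as in Lemma~\ref{lem:gamma}, so is
\[
(1-\sigma)(D+tK_\cF)+t(\Gamma+\sigma K_\cF)=(1-\sigma+t)H-(1-\sigma)(H-D)-tA.
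\]
Then $H$ is big on $W$, a contradiction.

So $W$ is invariant, and $\Gamma$ is pseudo-effective on $W$. Let $j<d$ be maximal with $H^j\cdot A^{d-j}\cdot W>0$. Since $K_\cF=H-A-\Gamma$, we have $K_\cF\cdot H^j\cdot A^{d-1-j}\cdot W<0$. By \eqref{eq:adj} and Theorem~\ref{thm:bb}, a general point of $W$ lies on an invariant curve $C$ with $H\cdot C=0$. Every such curve satisfies
\[
0<A\cdot C=-K\cdot C\leq-K_\cF\cdot C\leq2
\]
by Lemma~\ref{lem:gamma} and Proposition~\ref{prop:curve}(1). These curves have bounded degree, so every point of $W$ lies on a limit of them in the Chow variety. The support of the limit is preserved by the local flows. Its components are therefore invariant, and they are $H$-trivial because $H$ is nef.
\end{proof}

\begin{theorem}\label{thm:cone}
If $K$ is not nef, there is a nef Cartier divisor $H$ such that $H^\perp\cap\NE(X)$ is a $K$-negative extremal ray.
\end{theorem}

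\begin{proof}
Let $\mathcal U\subset N^1(X)_\R$ be the open set of classes $K+A$ with $A$ ample. If $K+A$ is not nef, then $K+\lambda A$ is nef but not ample for some $\lambda>1$. Proposition~\ref{prop:cover} then gives a curve with $(K+A)\cdot C<0$ and $A\cdot C\leq2$. Curves with $A\cdot C\leq2$ lie in finitely many numerical classes, locally uniformly in $A$. Hence the nef cone is locally rational polyhedral in $\mathcal U$. As $K$ is not nef, $\mathcal U$ meets the boundary of the nef cone. So it contains a rational point in the relative interior of a facet. Take for $H$ a multiple of that point.
\end{proof}

\section{Construction of a klt boundary}\label{sec:boundary}

In this section we prove Theorem~\ref{thm:boundary}. After replacing $H$ by a multiple, $H-K$ is ample by Kleiman's criterion. By Proposition~\ref{prop:cover}, every point of the nonempty set $N=\Null H$ lies on an invariant curve spanning $R$, and $K_\cF\cdot R<0$. So we may assume that $H-K_\cF$ is ample as well. If $K_X\cdot R<0$ we take $\Delta=0$. From now on we assume that
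\[
(K_X+cK_\cF)\cdot R=0\qquad\text{for a rational number }c\geq0.
\]
Then Proposition~\ref{prop:curve}(3) applies to every invariant curve spanning $R$.

By Theorem~\ref{thm:null}, there are an ample Cartier divisor $A$ and an integer $l>0$ with $\Bs|lH-A|=N$. We multiply both by a large integer. By Fujita's vanishing theorem and Castelnuovo--Mumford regularity \cite[Theorems 1.4.35 and 1.8.5]{Laz04}, we may then assume that $A+L$ is base point free for every nef Cartier divisor $L$.

\subsection{The estimate at a singular point}

For a positive multiple $m$ of $r$, let $S_m$ be the set of nonzero sections of the line bundles $\cO_X(mK_\cF+tH)$, $t\in\Z_{\geq0}$.

\begin{proposition}\label{prop:key}
Let $P\in N\cap\Sing^+\cF$ be a closed point, and let $v=\ord_E$ have center $P$. Then $H$ is big, and
\[
\inf_{m,\ s\in S_m}\frac{v_0(s)}m\leq\frac{A_X(v)}{c+1}.
\]
\end{proposition}

\begin{proof}
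Let $\partial$ be a generator at $P$ as in Proposition~\ref{prop:curve}(3), and let $(\hO,\fm)$ be the completed local ring at $P$. Fix a $\Q$-linear map $\pi\colon\CC\to\Q$ with $\pi(1)=1$. Decompose each $\hO/\fm^j$ into generalized eigenspaces of $\partial$, and group the eigenvalues $\alpha$ according to their \emph{weight} $\pi(\alpha)$. Every $g\in\hO$ becomes a convergent sum $\sum_ag_a$ of homogeneous elements of weight $a$. Weights add under multiplication and have bounded denominators, and $\partial$-stable ideals are homogeneous.

The ring $\hO$ is a domain of dimension $n$. Hence a local homomorphism from $\hO$ to a power series ring is injective if it pulls some $n$-form back to a nonzero form. In particular, $\hO$ embeds in the completed local ring $\CC[[z_1,\dots,z_n]]$ at a general point of $E=\{z_1=0\}$. This extends $v$, and so $w:=v_0$, to $\hO$. The ideals $\{w\geq j\}$ are $\partial$-stable, so $w(g)=\min_aw(g_a)$. Also $1\leq w\leq v$ on $\fm$.

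Choose nonzero homogeneous generators $x_1,\dots,x_d$ of $\fm$, of weights $a_1,\dots,a_d$, and put
\[
\rho=\min_{a_i<0}\frac{w(x_i)}{|a_i|}\in\Q_{>0}\cup\{\infty\}.
\]
For $0\leq\xi<\rho$, the number $\delta=\min_i(w(x_i)+a_i\xi)$ is positive. Expanding in monomials gives
\begin{equation}\label{eq:conv}
w(g_a)+a\xi\geq\delta j\qquad\text{whenever }g_a\in\fm^j.
\end{equation}

\medskip
\emph{Step 1.} We show that $(c+1)\rho\leq A_X(v)$. In particular $\rho$ is finite.

Let $0<\xi<\rho$ be rational. By \eqref{eq:conv}, for a suitable integer $b$ the formula $\phi(g)=\sum_az_1^{a\xi}g_a$ defines a local homomorphism
\[
\phi\colon\hO\longrightarrow\CC[[z_1^{1/b},z_2,\dots,z_n]].
\]
Define the \emph{order} of a meromorphic form $h\,(d\log z_1\wedge dz_2\wedge\dots\wedge dz_n)^{\otimes j}$ to be $\ord_{z_1}h$. A generator $\omega$ of $\hO\otimes\cO_X(rK_X)$ has order $rA_X(v)$.

The Lie derivative $L_\partial$ decomposes forms into weights, compatibly with $d$. So we may take $\omega$ homogeneous, and its weight is $r(\dv\partial)(P)=-r(c+1)$. Renumber the $x_i$ so that $\beta=d\log x_1\wedge\dots\wedge d\log x_n$ is nonzero as a form in $z$. Then $(dx_1\wedge\dots\wedge dx_n)^{\otimes r}=J\omega$ with $J\in\hO$ homogeneous. Thus $\omega=h\beta^{\otimes r}$, where $h=(x_1\cdots x_n)^r/J$ has weight $-r(c+1)$. Moreover,
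\[
\phi^*\beta=\bigwedge_{i=1}^n(d\log x_i+a_i\xi\,d\log z_1)=\beta+\xi\beta'
\]
with $\beta'$ independent of $\xi$. For all $\xi$ with at most one exception, the order of $\beta+\xi\beta'$ is at most that of $\beta$. For such $\xi$ the map $\phi$ is injective, and
\[
\phi^*\omega=z_1^{-r(c+1)\xi}\,h\,(\beta+\xi\beta')^{\otimes r}
\]
has order at most $r(A_X(v)-(c+1)\xi)$.

On the other hand, the valuation $\ord_{z_1}\circ\,\phi$ has a center on a log resolution of $X$. As $X$ is klt, near this center a generator of $\cO_X(rK_X)$ is a regular multiple of $(d\log t_1\wedge\dots\wedge d\log t_n)^{\otimes r}$ for local coordinates $t_i$. Each $d\log\phi(t_i)$ has at worst a logarithmic pole along $z_1=0$. So $\phi^*\omega$ has non-negative order, and $(c+1)\xi\leq A_X(v)$. Let $\xi\to\rho$.

\medskip
\emph{Step 2.} We find $y\in H^0(X,lH-A)$ and $k>0$ with $w(y_{-k})=k\rho$. Then $y\neq0$, so $H$ is big.

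By \eqref{eq:conv} we always have $w(g_a)+a\rho\geq0$. Hence
\[
\fp=\{g\in\hO\mid w(g_a)+a\rho>0\text{ for all }a\}
\]
is a $\partial$-stable ideal. It contains each $x_i$ with $a_i\geq0$, but no power of an $x_i$ which attains the minimum defining $\rho$. All sections of $lH-A$ vanish at $P$, so it suffices to find one whose germ is not in $\fp$. Suppose that there is none.

Let $\fq$ be maximal among the $\partial$-stable primes with $\fp\subset\fq\neq\fm$. The maximal ideal of $\hO/\fq$ is generated in negative weights, so its weight spaces are finite-dimensional. Hence it contains some $g\neq0$ with $\partial g=\alpha g$ and $\pi(\alpha)<0$. The minimal primes of $(g)$ are stable, so $\dim\hO/\fq=1$ by maximality of $\fq$. On the normalization $\CC[[z]]$ of $\hO/\fq$ we have $\partial z=\alpha'z+\cdots$, where $\alpha'=\alpha/\ord_zg$ has negative weight.

Let $W\subset X$ be the Zariski closure of this formal curve. It is invariant, it is not contained in $\Sing^+\cF$, and it lies in $\Bs|lH-A|=N$. So the general leaf of $\cF_W$ is algebraic, and its closure spans $R$. The rational first integrals of $\cF_W$ therefore form a field of transcendence degree $\dim W-1$. This field embeds in the kernel of $\partial$ on $\CC((z))$, which is $\CC$. Thus $W$ is a curve spanning $R$. By Proposition~\ref{prop:curve}(3), $\alpha'$ is a positive integer, a contradiction.

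\medskip
\emph{Step 3.} We construct many sections with distinct leading weights.

Let $0<\xi<\rho$ be irrational, and put $w^\xi(g)=\min_a(w(g_a)+a\xi)$ for $g\neq0$. By \eqref{eq:conv} the minimum is attained. It is attained at a unique weight $a$, and we put $\wt(g)=a$ and $\ell(g)=w(g_a)$. The leading term of a product is the product of the leading terms, so $w^\xi$ is a valuation and $\wt$ and $\ell$ are additive. They vanish on units, and $w\leq\ell$.

Take $y$ as in Step 2, with $k$ minimal for this $y$. We have
\[
w(y_a)+a\xi=\frac\xi\rho\bigl(w(y_a)+a\rho\bigr)+\Bigl(1-\frac\xi\rho\Bigr)w(y_a),
\]
and the non-negative numbers $w(y_a)+a\rho$ have bounded denominators. So we can fix $\xi$ close enough to $\rho$ that
\[
\wt(y)=-k,\qquad\ell(y)=k\rho.
\]

By Proposition~\ref{prop:curve}(3), $1$ is an integral combination of the $a_i$. Approximating the $x_i$ by regular functions, we find a rational function with $\wt=1$. As $H$ is big, it is a quotient $f/f'$ of two sections of a multiple of $H$.

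Let $p$ be a large integer and put $q=\lceil k\rceil$. For $1\leq i\leq p$, the divisor $plH-i(lH-A)$ is base point free. So $plH$ has a section $y_i$ which equals $y^i$ times a unit at $P$. Put
\[
s_{ij}=y_i\,f^jf'^{\,q-1-j},\qquad1\leq i\leq p,\quad0\leq j<q.
\]
These are $pq$ sections of one multiple of $H$. Up to a common constant $\wt(s_{ij})=j-ik$, and these numbers are distinct because $q-1<k$. Also $\ell(s_{ij})=ik\rho+O(1)$, uniformly in $p$.

\medskip
\emph{Step 4.} We take the Wronskian $\Wr=\det(\partial^hs_{ij})$, where $0\leq h<pq$. By \eqref{eq:change} it is a section of $\binom{pq}2K_\cF+tH$, for some $t\geq0$, on the smooth locus of $X$. By normality, $\Wr^r$ extends to $X$. We claim that $w^\xi(\Wr)=\sum w^\xi(s_{ij})$.

Since $w^\xi(\partial g)\geq w^\xi(g)$, the vector field $\partial$ induces a derivation of degree zero on the graded domain associated with $w^\xi$. We must show that the initial forms $\bar s_{ij}$ have nonzero Wronskian. The graded pieces are finite-dimensional by \eqref{eq:conv}. On the piece containing $\bar s_{ij}$, all eigenvalues of $\partial$ have weight $\wt(s_{ij})$. So the series $e^{T\partial}\bar s_{ij}$ are nonzero exponential polynomials in $T$ with pairwise disjoint sets of exponents. They are therefore linearly independent over the fraction field of the graded domain. Hence their Wronskian with respect to $T$ is nonzero. It equals $e^{T\partial}\det(\partial^h\bar s_{ij})$, which proves the claim.

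As $\xi$ is irrational, the claim gives $\ell(\Wr)=\sum\ell(s_{ij})$. Therefore
\[
\frac{w(\Wr)}{\binom{pq}2}\leq\frac{\frac12p^2qk\rho+O(p)}{\frac12p^2q^2+O(p)}\ \xrightarrow[p\to\infty]{}\ \frac kq\,\rho\leq\rho.
\]
Taking $s=\Wr^r$ and using Step 1 finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:boundary}}

\begin{proof}
The set $N\cap\Sing^+\cF$ is nonempty by Proposition~\ref{prop:curve}(3), so $H$ is big by Proposition~\ref{prop:key}.

\medskip
\emph{Step 1.} We construct an ideal with mild singularities. In a chart, let $\widetilde\fa_m\subset\cO_{\tU}$ be the $\partial$-stable ideal generated by all $\partial^ks$ with $s\in S_m$ and $k\geq0$. Let $\fa_m\subset\cO_U$ be the integral closure of the ideal generated by their $r$-th powers. For every divisorial $v$ centered in $U$,
\[
v(\fa_m)=r\,v(\widetilde\fa_m)=r\min_{s\in S_m}v_0(s).
\]
Hence the $\fa_m$ glue to ideal sheaves on $X$, and $\fa_m\fa_{m'}\subset\fa_{m+m'}$. They are trivial outside $N$, because $\Bs|lH-A|=N$ and $mK_\cF+jA$ is base point free for $j\gg0$.

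By Proposition~\ref{prop:key} and Lemma~\ref{lem:uniform}, there is a single $m$ such that
\[
\Bigl(c+\frac23\Bigr)\frac{v(\fa_m)}{rm}\leq A_X(v)
\]
for every divisorial $v$ whose center is a closed point of $N\cap\Sing^+\cF$. Log canonicity at a closed point can be tested on the divisors centered at that point, and $X$ is klt. So for $\lambda=c+\frac12$, the pair $(X,\fa_m^{\lambda/rm})$ is klt along $N\cap\Sing^+\cF$.

Its non-klt locus $V$ is thus a closed subset of $N$ disjoint from $\Sing^+\cF$. The preimage of $V$ in a chart is the non-klt locus of $(\tU,\widetilde\fa_m^{\lambda/m})$, which is preserved by the flow of $\partial$. So if $x\in V$, then $V$ contains the invariant curve through $x$ which spans $R$. This curve meets $\Sing^+\cF$ by Proposition~\ref{prop:curve}(3). Hence $V$ is empty.

\medskip
\emph{Step 2.} We turn the ideal into a divisor. Let $\mu\colon Y\to X$ be a log resolution of $(X,\fa_m)$, and write $\fa_m\cO_Y=\cO_Y(-rmF)$. Cover $X$ by finitely many charts. There is an integer $j$ such that, over each of them, $\fa_m\cO_Y$ is generated by elements $(\partial^ks)^r$ with $s\in H^0(X,mK_\cF+tH)$ and $k,t\leq j$.

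Let $Z\subset Y$ be a curve. One of these elements generates $\fa_m\cO_Y$ at the generic point of $Z$. Choose it with $k$ minimal. Lemma~\ref{lem:leading} gives
\[
\bigl(\mu^*(mK_\cF+tH+kK_\cF)-mF\bigr)\cdot Z\geq0.
\]
Since $H$ and $H-K_\cF$ are nef, it follows that $\mu^*(mK_\cF+2jH)-mF$ is nef. Fix an integer $t>2j/m$. Then $L=\mu^*(K_\cF+tH)-F$ is nef and big.

Write $K_Y+\Delta_Y=\mu^*K_X+\lambda F$. By Step 1, $(Y,\Delta_Y)$ is sub-klt. By Kodaira's lemma and Bertini's theorem, there is a $\Q$-divisor $0\leq L'\sim_\Q\lambda L$ such that $(Y,\Delta_Y+L')$ is sub-klt. Put $\Delta=\mu_*(\lambda F+L')$. Then $\Delta\sim_\Q\lambda(K_\cF+tH)$ and $\mu^*\Delta=\lambda F+L'$. So $(X,\Delta)$ is klt, and
\[
(K_X+\Delta)\cdot R=(\lambda-c)\,K_\cF\cdot R<0.\qedhere
\]
\end{proof}

\section{Minimal Model Program}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1.} We show that the MMP can be run. Suppose that $K$ is not nef. Theorem~\ref{thm:cone} gives a $K$-negative extremal ray $R$, and Theorem~\ref{thm:boundary} gives a klt pair $(X,\Delta)$ which is negative on $R$. By Theorem~\ref{thm:classical}, the contraction $f\colon X\to Z$ of $R$ exists. If $\dim Z<\dim X$, it is a Mori fiber space.

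Otherwise, let $X\dashrightarrow X'$ be the divisorial contraction or the $(K_X+\Delta)$-flip. For some $a>0$, the divisor $K-a(K_X+\Delta)$ is $\R$-linearly equivalent to a pullback from $Z$. So this is a step of the $K$-MMP, and $X'$ is projective, $\Q$-factorial and klt. Let $\cF'$, $B'$ and $K'$ be the transforms on $X'$. On a common resolution with maps $p$ to $X$ and $q$ to $X'$, write
\[
p^*K=q^*K'+G'.
\]
By the negativity lemma \cite[Lemmas 3.38 and 3.39]{KM98}, $G'\geq0$, and $\Supp G'$ contains the whole preimage of $f(\Exc f)$. The discrepancy of each divisor $E$ increases by $\ord_EG'$. Hence $(X',\cF',B',\bM)$ is lc, and we can continue. For the same reason,
\begin{equation}\label{eq:gain}
v(G')\leq A_{\cF'}(v)\quad\text{for every divisorial valuation }v.
\end{equation}

\medskip
\emph{Step 2.} We show that every $K$-MMP terminates. The ray of any step $f\colon X\to Z$ is cut out by the pullback $H$ of an ample divisor on $Z$, and we may assume that $H-K$ is ample. So Step 1 applies to it. Divisorial contractions lower the Picard number and flips preserve it. It therefore suffices to show that a flip lowers the number of connected components of $\Sing^+\cF$.

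By Proposition~\ref{prop:cover}, the flipping contraction $f$ contracts an invariant curve $C$ with $K_\cF\cdot C<0$. As $H$ is big and $H\cdot C=0$, some effective divisor is negative on $C$. So $\Exc f$ meets $\Sing^+\cF$, by Proposition~\ref{prop:curve}(2).

On the other hand, let $P'\in\Sing^+\cF'$ be a closed point, and let $v$ be a divisorial valuation with center $P'$. The valuation $v_0$, formed on $X'$, also has center $P'$. By \eqref{eq:gain} and Lemma~\ref{lem:val} we have $v_0(G')=0$. Thus $P'$ does not lie over $f(\Exc f)$.

Both $X$ and $X'$ are isomorphic to $Z$ outside $f(\Exc f)$. Hence
\[
\Sing^+\cF'\cong\Sing^+\cF\setminus\Exc f.
\]
The left side is compact, and the right side is a proper open subset of $\Sing^+\cF$. So it is the union of some, but not all, of the connected components of $\Sing^+\cF$.

\medskip
\emph{Step 3.} The MMP thus ends with a minimal model or with a Mori fiber space. The divisor $G'$ in Step 1 is effective, so $K$ is pseudo-effective if and only if $K'$ is. A nef divisor is pseudo-effective, and a divisor which is negative on the fibers of a Mori fiber space is not. This gives (1) and (2).
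\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D.~Hacon, J.~M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[Bir17]{Bir17} C.~Birkar, \emph{The augmented base locus of real divisors over arbitrary fields}, Math. Ann. \textbf{368} (2017), 905--921.

\bibitem[BM16]{BM16} F.~Bogomolov, M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Simons Symposia, Springer, 2016, 21--51.

\bibitem[Bru15]{Bru15} M.~Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem[CMS26]{CMS26} P.~Cascini, R.~Mascharak, C.~Spicer, \emph{Foliated minimal models and flops}, arXiv:2608.09663.

\bibitem[CP19]{CP19} F.~Campana, M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

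\bibitem[CS20]{CS20} P.~Cascini, C.~Spicer, \emph{On the MMP for rank one foliations on threefolds}, arXiv:2012.11433.

\bibitem[CS24]{CS24} P.~Cascini, C.~Spicer, \emph{Foliation adjunction}, arXiv:2309.10697.

\bibitem[CS26]{CS26} P.~Cascini, C.~Spicer, \emph{Recent progress on the Minimal Model Program for foliations}, arXiv:2604.09027.

\bibitem[Ete21]{Ete21} A.~Etesse, \emph{Geometric generalized Wronskians. Applications in intermediate hyperbolicity and foliation theory}, arXiv:2108.02993.

\bibitem[JM12]{JM12} M.~Jonsson, M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

\bibitem[KM98]{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

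\bibitem[LiC22]{CLi22} C.~Li, \emph{$G$-uniform stability and K\"ahler--Einstein metrics on Fano varieties}, Invent. Math. \textbf{227} (2022), 661--744.

\bibitem[Li25]{Li25} M.~Li, \emph{MMP for generalized foliated threefolds of rank one}, arXiv:2506.23708.

\bibitem[Li26]{Li26} M.~Li, \emph{On the generalized foliated cone theorem of rank one}, arXiv:2611.32733.

\bibitem[LLM23]{LLM23} J.~Liu, Y.~Luo, F.~Meng, \emph{On global ACC for foliated threefolds}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[LMX24]{LMX24} J.~Liu, F.~Meng, L.~Xie, \emph{Minimal model program for algebraically integrable foliations on klt varieties}, arXiv:2404.01559.

\bibitem[McQ04]{McQ04} M.~McQuillan, \emph{Semi-stable reduction of foliations}, IH\'ES preprint.

\bibitem[McQ08]{McQ08} M.~McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. \textbf{4} (2008), 877--1012.

\bibitem[Miy87]{Miy87} Y.~Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, in: Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Amer. Math. Soc., 1987, 245--268.

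\bibitem[MP13]{MP13} M.~McQuillan, D.~Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. \textbf{95} (2013), 279--319.

\bibitem[MT16]{MT16} J.~Martens, M.~Thaddeus, \emph{Variations on a theme of Grothendieck}, Compos. Math. \textbf{152} (2016), 62--98.

\bibitem[Per01]{Per01} J.~V.~Pereira, \emph{Vector fields, invariant varieties and linear systems}, Ann. Inst. Fourier \textbf{51} (2001), 1385--1405.

\bibitem[Sei66]{Sei66} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem[Sei67]{Sei67} A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

\bibitem[Spi20]{Spi20} C.~Spicer, \emph{Higher-dimensional foliated Mori theory}, Compos. Math. \textbf{156} (2020), 1--38.

\end{thebibliography}

\end{document}
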